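\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\TT}{\mathbb T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\bL}{\overline\Lambda}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}

\title[Finiteness for tangle equations and Dehn surgeries]{Finiteness for tangle equations and Dehn surgeries, via the Kauffman bracket}
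\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sikora conjectured that every system of tangle equations
$$N(X+T_1)=L_1,\qquad N(X+T_2)=L_2$$
has finitely many solutions $X$. We show that this fails when the rational tangles $T_1,T_2$ are at distance one, and that it holds for all knots $L_1,L_2$ when the distance is at least three.

The second result comes from a finiteness theorem for Dehn surgery: for any two $\Z/2$-homology spheres and any $\Delta\geq 3$, only finitely many knots in the first one have a distance $\Delta$ surgery yielding the second. The manifolds may be Haken and the knots are arbitrary.

The main tool is a Kauffman bracket analogue of the norm estimate behind the Cyclic Surgery Theorem. It bounds the Culler--Shalen norm of a knot exterior by the dimensions of the skein modules of two of its fillings.
\end{abstract}

\maketitle

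\section{Introduction}

\subsection{Systems of tangle equations}
In the model of Ernst and Sumners \cite{ES}, an enzyme acts on circular DNA by exchanging one rational tangle for another. The rest of the molecule is then a $2$-tangle $X$ satisfying
\begin{equation}\label{e.sys}
N(X+T_1)=L_1\quad\text{and}\quad N(X+T_2)=L_2.
\end{equation}
Here $N$ is the numerator closure, $L_1,L_2$ are given links, and $T_i=\langle p_i/q_i\rangle$ are distinct rational tangles. We call $|p_1q_2-p_2q_1|$ the \underline{distance} of the system.

Sikora showed that the number of solutions of \eqref{e.sys} can be arbitrarily large, and he conjectured that it is always finite, \cite[Sec.~2.3]{Si}. We disprove that conjecture at distance one, and we prove it for knots at every distance greater than two.

\begin{theorem}[Proof in Sec.~\ref{s.infinite}]\label{t.infinite}
For any $T_1,T_2$ at distance one there are a hyperbolic knot $L_1$ and a $2$-component link $L_2$ for which \eqref{e.sys} has infinitely many solutions.
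\end{theorem}

\begin{theorem}[Proof in Sec.~\ref{s.general}]\label{t.tangle}
If $L_1,L_2$ are knots and the distance is at least three, then \eqref{e.sys} has finitely many solutions.
\end{theorem}

We do not settle the remaining cases: distance two, distance one between two knots, and larger distances for links of several components.

\subsection{Finiteness of Dehn surgeries}
A \underline{$\Z/2$-sphere} is a closed oriented $3$-manifold $Y$ with $H_1(Y;\Z/2)=0$. Integral homology spheres and double branched covers of knots are examples. We deduce Theorem~\ref{t.tangle} from the main result of this paper:

\begin{theorem}[Proof in Sec.~\ref{s.general}]\label{t.main}
Let $Y,Y'$ be $\Z/2$-spheres and let $\Delta\geq 3$. Up to homeomorphisms of $Y$, only finitely many knots in $Y$ yield $Y'$ by a surgery whose slope is at distance $\Delta$ from the meridian.
\end{theorem}

\begin{corollary}
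(1) For $|n|\geq 3$, every $3$-manifold is the $1/n$-surgery on at most finitely many knots in $S^3$.\\
(2) If $m,n$ are odd integers and $|m-n|>2$, then a knot in $S^3$ is determined up to finite ambiguity by its $m$-surgery together with its $n$-surgery.
\end{corollary}

Theorem~\ref{t.main} is false for $\Delta=1$. Osoinach \cite{Os} found infinitely many knots with a common $0$-surgery, and such families exist for every integral slope, \cite{AJLO}.

Earlier positive results restrict the manifolds, the knots or the distance. The Cyclic Surgery Theorem \cite{CGLS} treats $Y,Y'$ with cyclic fundamental groups. Lackenby \cite{La} proved finiteness for exceptional and norm-reducing surgeries of distance at least two, under a homological hypothesis which fails in rational homology spheres. Baker, Gordon and Luecke \cite{BGL} bounded bridge numbers of the knots dual to non-integral surgeries in $S^3$. For hyperbolic knots and $\Delta\geq 58$, finiteness follows from the work of Hodgson and Kerckhoff \cite{HK}, since the knot or its dual is then a short geodesic. For small $\Delta$ both slopes may be short, and that argument does not apply.

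\subsection{Connection with skein modules and the $A$-polynomial}
Let $\cS(Y)$ be the Kauffman bracket skein module of $Y$ over $\C(A)$. It is finite dimensional for closed $Y$, \cite{GJS}. For a manifold $M$ bounded by a torus, let $\|\cdot\|_D$ be the Culler--Shalen norm of a norm curve $D$ of $M$, as defined in Sec.~\ref{s.curves}.

\begin{theorem}[Proof in Sec.~\ref{s.skein}]\label{t.skein}
If the Dehn fillings $M(\alpha)$ and $M(\beta)$ are $\Z/2$-spheres and $\Delta(\alpha,\beta)\geq 3$, then
$$\sum_D\big(\|\alpha\|_D+\|\beta\|_D\big)\leq 12\big(\dim\cS(M(\alpha))+\dim\cS(M(\beta))\big),$$
where the sum is over all norm curves of $M$.
\end{theorem}

The method of \cite{CGLS} estimates the norm of a slope by counting characters of the filling. Ideal points and positive dimensional families of characters obstruct that count when the filling is Haken. Counting skeins avoids both difficulties, so Theorem~\ref{t.skein} needs no assumption on essential surfaces or boundary slopes. (For generic slopes, skein modules of fillings were compared with character varieties in \cite{DKS,Ki}.)

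In Sec.~\ref{s.volume} we show that the hyperbolic exteriors of the knots in Theorem~\ref{t.main} have no short geodesics, and that the geometric factors of their $A$-polynomials form a finite set. In Sec.~\ref{s.hyp} we bound their volumes. Sec.~\ref{s.general} treats the non-hyperbolic exteriors.

\section{Preliminaries}

\subsection{Dehn fillings}
All $3$-manifolds are oriented and all homeomorphisms preserve orientation. A \underline{knot manifold} is a compact connected $3$-manifold bounded by a torus. Slopes are represented by primitive homology classes. We will often use the fact that closed surfaces in a $\Z/2$-sphere are orientable and separating.

Let $W$ be a compact irreducible $3$-manifold with incompressible boundary, and let $\alpha,\beta$ be slopes at distance at least three on a torus $T\subset\p W$. We need the following known results. In (F1) and (F5), assume that no incompressible annulus joins $T$ to another component of $\p W$.
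\begin{itemize}
\item[(F1)] $W(\alpha)$ and $W(\beta)$ do not both have compressible boundary, \cite{Wu1}.
\item[(F2)] If $W(\beta)$ has compressible boundary and $W(\alpha)$ is reducible, then $W$ is the exterior of a cable knot, \cite{Sch}. In particular, a primitive element of $\pi_1(T)$ is a proper power in $\pi_1(W)$.
\item[(F3)] $W(\alpha)$ and $W(\beta)$ are not both reducible, \cite{GL}.
\item[(F4)] If $W$ has no essential annuli or tori and $W(\alpha)$ is reducible, then $W(\beta)$ has no essential annuli, \cite{Wu2,Qi}.
\item[(F5)] If $W(\beta)=F\times I$ for a closed surface $F$ of genus at least two, then $W(\alpha)$ has incompressible boundary and is not a product, \cite{Ni}.
\end{itemize}
We also need the uniform Dehn surgery theorem of \cite{HK}:
\begin{itemize}
\item[(F6)] Let $W$ be a cusped hyperbolic manifold with a real homology class $c_i$ of normalized length $\ell_i$ on each cusp, and let $\kappa=\sum\ell_i^{-2}<1/58$. Then $W$ has a hyperbolic structure with generalized Dehn surgery coefficients $c_i$. It is infinitesimally rigid relative to these coefficients, and they parametrize the nearby structures. Its volume is $\vol(W)-(\pi^2+o(1))\kappa$ as $\kappa\to0$, uniformly in $W$. If the $c_i$ are slopes, then the cores of the filling are geodesics of universally bounded length.
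\end{itemize}

\subsection{Norm curves and volume}\label{s.curves}
Let $M$ be a knot manifold and let $\TT=\Hom(H_1(\p M),\C^*)$. Each $r\in H_1(\p M)$ defines a function $u_r$ on $\TT$. The inversion $\theta$ of $\TT$ has four fixed points.

Consider the variety of pairs $(\chi,u)$, where $\chi$ is an $SL_2(\C)$-character of $\pi_1(M)$, $u\in\TT$, and $\chi(r)=u_r+u_r^{-1}$ for all $r$. A \underline{norm curve} is a one-dimensional component $D$ of this variety such that
\begin{itemize}
\item at a generic point of $D$, $\chi$ is irreducible and $\dim H^1(M;\Ad\chi)=1$,
\item $u_r$ is non-constant on $D$ for all $r\neq0$.
\end{itemize}
For any curve $D$ mapping to $\TT$ we put
$$\|r\|_D=2\deg(u_r|_D)=\sum_x|\mathrm{ord}_x\,u_r|,$$
where $x$ runs over the smooth projective model of $D$. This is a seminorm in $r$, and a norm if $D$ is a norm curve. If $M$ is hyperbolic, then a lift of its holonomy lies on a norm curve, \cite{CGLS}, which we call the \underline{canonical curve}. Its Galois conjugates are norm curves too.

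Each character $\chi$ has a volume $\Vol(\chi)$. This is a bounded function, which vanishes at reducible characters and equals $\vol(M)$ at the holonomy. On any curve of pairs $(\chi,u)$, the form $d\Vol$ is a fixed non-zero multiple of
$$\eta=\log|u_\mu|\,d\arg u_\lambda-\log|u_\lambda|\,d\arg u_\mu,$$
where $\mu,\lambda$ is a positive basis of $H_1(\p M)$, \cite{CCGLS,Du}. So $\eta$ is exact there. Integrating it around an ideal point $x$ gives
\begin{equation}\label{e.unit}
|u_s(x)|=1\quad\text{if some $u_r$ has a pole at $x$ and }\mathrm{ord}_x\,u_s=0.
\end{equation}

\section{A system with infinitely many solutions}\label{s.infinite}

We adapt Osoinach's annulus twist \cite{Os} to tangles. Suppose that an annulus in $S^3$ has boundary $a\cup a'$. Perform $1/n$ surgery on $a$ and $-1/n$ surgery on $a'$, relative to the framing by the annulus. The result is identified with $S^3$ by a homeomorphism which is the identity away from the annulus. An arc crossing the annulus acquires $n$ turns along its core.

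\begin{proof}[Proof of Theorem~\ref{t.infinite}]
Let $c$ be an unknot with a neighborhood $c\times D^2$, where $D^2\subset\C$. Let $D_0,\dots,D_3$ be disjoint meridian disks of the complementary solid torus, with $\p D_j=c\times\{i^j\}$. Join $D_1$ to $D_2$, and $D_2$ to $D_3$, by disjoint tubes running straight through the balls between these disks. This gives a pair of pants $\Pi$. The annuli
$$A_1=c\times[-i,i]\quad\text{and}\quad A_2=D_0\cup(c\times[-1,1])\cup\Pi$$
have the same boundary $a\cup a'$ and induce the same framing on it. Their interiors meet along $c$.

Let $B$ be a regular neighborhood of $(c\times D^2)\cup D_0\cup\Pi$. Its complement has two components, one on each side of $D_0$, each bounded by a torus. Form a knot $L_1$ from two short arcs crossing $B$ through $D_0$ and one arc in each of these components. By \cite{My}, the last two arcs can be chosen with irreducible, $\p$-irreducible, atoroidal and anannular exteriors in their components. The exterior of $L_1$ in $B$ is a book of $I$-bundles whose pages, $\Pi$ and $D_0-L_1$, have negative Euler characteristic. Hence, the exterior of $L_1$ is glued from three pieces along incompressible surfaces, and the usual cut and paste argument shows that it has no essential tori or annuli. So $L_1$ is hyperbolic, and the groups of both pages inject into the group $\Gamma$ of $L_1$.

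The knot $L_1$ misses $A_1$ and meets $A_2$ in two points. Join these points by an arc $k=k'mk''$ in $A_2$ which crosses $c$ twice, with the middle part $m$ running through $\Pi$ and separating $a$ from $a'$. A ball neighborhood of $k$ meets $A_2$ in a disk and $L_1$ in two arcs crossing that disk. Replace them by two arcs parallel to $k$, one on each side of the disk. This is a rational replacement of distance one, and it produces a $2$-component link $L_2$ which misses $A_2$. We can parametrize the ball so that the old and the new arcs form $T_1$ and $T_2$.

Perform the above surgery on $a\cup a'$ and let $X_n$ be the tangle outside of the ball. Since $L_i$ misses $A_i$, we have $N(X_n+T_i)=L_i$ for $i=1,2$ and all $n$.

It remains to distinguish the $X_n$. The identification given by $A_1$ takes $k$ to an arc $k_n$ homotopic to $k'c^nmc^{-n}k''$. By Mostow rigidity, $X_n$ determines the length, outside of a fixed cusp of $L_1$, of the geodesic homotopic to $k_n$. View $c$ and $m$ as elements of $\Gamma$. Then that length is the distance between $c^{-n}H'$ and $mc^{-n}H''$, where $H',H''\subset\HH^3$ are the horoballs at the ends of lifts of $k'$ and $k''$. Since $D_0-L_1$ is $\pi_1$-injective, $c$ does not commute with the meridians stabilizing $H'$ and $H''$. Hence, $c^{-n}H'$ and $c^{-n}H''$ shrink to a fixed point $\zeta$ of $c$ as $n\to\infty$. Since $\Pi$ is $\pi_1$-injective, $m$ does not commute with $c$, so $m\zeta\neq\zeta$. The lengths therefore tend to infinity.
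\end{proof}

\section{Skein modules of Dehn fillings}\label{s.skein}

Let $R$ be the localization of $\C[A]$ at the prime $h=A+1$, and let $K=\C(A)$. We write $\cS_R$ for skein modules over $R$, so that $\cS=\cS_R\otimes K$. The quotient $\cS_R(M)/h$ is the coordinate ring of the character scheme of $M$, a knot corresponding to minus its trace, \cite{Bu,PS}. Thus each character $\chi$ defines an evaluation $ev_\chi:\cS_R(M)\to\C$.

In this section $M$ is a knot manifold and $M(\alpha)$ is a $\Z/2$-sphere.

\subsection{The quantum torus}
Let $\cQ$ be the noetherian $R$-algebra with basis $e_r$, for $r\in H_1(\p M)$, and product $e_re_s=A^{r\cdot s}e_{r+s}$. Let $\theta(e_r)=e_{-r}$. By \cite{FG}, the skein algebra of $\p M$ is $\cQ^\theta$, a slope $r$ corresponding to $e_r+e_{-r}$. We identify $\cQ/h$ with $\cO=\C[\TT]$ so that $e_r=-u_r$ for primitive $r$. Put
$$\cF_R=\cQ\otimes_{\cQ^\theta}\cS_R(M)\quad\text{and}\quad\cF=\cF_R\otimes K.$$
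Then $\theta$ acts on $\cF_R$, with the invariant part $\cS_R(M)$. Jordan and Romaidis \cite{JR} proved that $\cS(M)$ is finitely generated over the skein algebra of $\p M$. So $\cF$ is finitely generated over $\cQ_K=\cQ\otimes K$.

Let $x=-e_\alpha$ and $y=e_\delta$, where $\alpha\cdot\delta=1$. A superscript ``$-$'' will denote the $(-1)$-eigenspace of $\theta$.

\begin{lemma}\label{l.glue}
$\cS(M(\alpha))\cong\big(\cF/(x-1)\cF\big)^-\cong\big(\cF/(x+1)\cF\big)^-.$
\end{lemma}

\begin{proof}
Let $V$ be the filling solid torus. We first check that
\begin{equation}\label{e.tensor}
\cS(M(\alpha))=\cS(V)\otimes_{\cQ_K^\theta}\cS(M),
\end{equation}
cf.~\cite{GJV}. Consider the algebra of skeins in $\p M\times I$ with two endpoints on each side, modulo the skeins which miss the middle torus. There the half twist $\sigma$ is a scalar $A^{\pm1}$. Let $X_j$ and $Y_j$ be the braids moving the $j$-th point along $\alpha$ and along $\delta$, with constant framing. In the braid group of the torus, $X_1X_2$ is central, $X_2=\sigma X_1\sigma$, and the commutator of $X_1$ and $Y_2$ is conjugate to $\sigma^{\pm2}$. So in the quotient $Y_2$ commutes with $X_1^2$, while $X_1Y_2=A^{\pm2}Y_2X_1$. Since $A^4\neq1$, the quotient is zero. Hence, two parallel strands are a combination of skeins missing the middle torus.

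The kernel of $\cS(M)\to\cS(M(\alpha))$ is spanned by the differences of two links related by passing an arc through the core of $V$. Pull that arc into a collar of $\p M$ and apply the above to its two ends. The difference becomes a sum of terms $t\cdot s$, where $s\in\cS(M)$ and $t\in\cQ_K^\theta$ vanishes in $\cS(V)$. This proves \eqref{e.tensor}.

Next, $\cS(V)\cong(\cQ_K/(x-1)\cQ_K)^-$, where the $(n-1)$-st Jones--Wenzl coloring of the core corresponds to $y^n-y^{-n}$. Indeed, the slopes $\alpha$ and $\delta$ generate $\cQ_K^\theta$. On both sides $\alpha$ acts on these bases by $-A^{2n}-A^{-2n}$, and $\delta$ acts by the Chebyshev recursion. This gives the first isomorphism.

For the second one, take $w\in H^1(M;\Z/2)$ with $w(\alpha)=1$. Multiplying each link and each $e_r$ by the sign which $w$ assigns to it defines a bijection of $\cF$. It commutes with $\theta$ and anticommutes with $x$.
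\end{proof}

\subsection{A lower bound for the dimension}
A \underline{lattice} is a finitely generated $\theta$-invariant $\cQ$-submodule $\Lambda\subset\cF$ which spans $\cF$ over $K$. Then $\bL=\Lambda/h\Lambda$ is a finitely generated $\cO$-module. For an irreducible curve $C\subset\TT$, let $n_C$ be the multiplicity of $\bL$ along $C$. By the usual Jordan--H\"older argument, it does not depend on $\Lambda$. Let $m(C)$ be the sum of the multiplicities $m_p(C)$ of $C$ at the four fixed points $p$ of $\theta$.

\begin{proposition}\label{p.index}
The support of $\bL$ has dimension at most one, and
$$4\dim\cS(M(\alpha))\geq\sum_C n_C\big(\|\alpha\|_C-m(C)\big).$$
\end{proposition}

\begin{proof}
Let $G$ be a finitely generated module over $K[x^{\pm1}]$ or $\C[x^{\pm1}]$ with a compatible action of $\theta$. Define $\tau(G)$ to be the sum of the traces of $\theta$ on the kernel and on the cokernel of $x-1$. This is the Lefschetz number of $\theta$ on the complex $(x-1)\otimes G\to G$, where $(x-1)$ is the ideal, so it is additive in exact sequences. It vanishes if $G$ is a sum of two submodules exchanged by $\theta$. Since the dimensions of the cokernel and of the kernel differ by $\rk G$,
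\begin{equation}\label{e.tau}
2\dim\big(G/(x-1)G\big)^-\geq\rk G-\tau(G).
\end{equation}

\emph{Step 1: a filtration.} Choose a finite $\theta$-invariant generating set of $\Lambda$. Let $\Lambda_n$ be the $R[x^{\pm1}]$-span of its translates by $y^j$, for $|j|\leq n$. Let $\cF_n=\Lambda_n\otimes K$, and let $\bL_n$ be the image of $\Lambda_n$ in $\bL$. The sum $\bigoplus\Lambda_n$ is a finitely generated graded module over a noetherian ring. That ring is generated over $R[x^{\pm1}]$ by three elements of degree one: the inclusion $z$, and the multiplications $y_\pm$ by $y^{\pm1}$. They satisfy $y_+y_-=z^2$.

Let $G$ be any finitely generated graded module over that ring, with an action of $\theta$, and with $zG=0$. The elements killed by both $y_+$ and $y_-$ form a finitely generated submodule, so their degrees are bounded. Hence, for large $n$,
\begin{equation}\label{e.split}
G_n=(y_+G)_n\oplus(y_-G)_n,\quad\text{and } y_\pm:(y_\pm G)_n\to(y_\pm G)_{n+1}\text{ is bijective.}
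\end{equation}
The two summands are exchanged by $\theta$.

\emph{Step 2: specialization.} Apply \eqref{e.split} to $\bigoplus\cF_n/\cF_{n-1}$. Since $y$ conjugates $x$ to $A^{\pm2}x$, the finitely many eigenvalues of $x$ on each summand get multiplied by $A^{\pm2}$ when $n$ increases by one. So $x-1$ is injective on $\cF_n/\cF_{n-1}$ for large $n$. Hence, $\cF_n/(x-1)\cF_n$ embeds into $\cF/(x-1)\cF$ for large $n$. By Lemma~\ref{l.glue} and \eqref{e.tau},
$$2\dim\cS(M(\alpha))\geq\rk\cF_n-\tau(\cF_n).$$
The complex $(x-1)\otimes\Lambda_n\to\Lambda_n$ is $R$-flat and has finitely generated homology. So each of its $\theta$-eigenspaces has the same Euler characteristic over $K$ as modulo $h$. That is, $\cF_n$ and $\Lambda_n/h\Lambda_n$ have the same rank and the same $\tau$.

The kernel of $\bigoplus\Lambda_n/h\Lambda_n\to\bigoplus\bL_n$ is killed by a power of $z$. By \eqref{e.split}, applied to its filtration by powers of $z$, it has $\tau=0$ in large degrees. Therefore, for large $n$,
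\begin{equation}\label{e.special}
2\dim\cS(M(\alpha))\geq\rk\bL_n-\tau(\bL_n).
\end{equation}

\emph{Step 3: localization at fixed points.} For a fixed point $p$ of $\theta$, let
$$t_p=\tfrac12\sum_i(-1)^i\tr\big(\theta\mid\Tor_i^{\cO}(\bL,\C_p)\big).$$
Apply \eqref{e.split} to $\bigoplus\bL_n/\bL_{n-1}$. It shows that, for large $n$, the number $\tau(\bL_n)$ is constant and that $y-y^{-1}:\bL_n\to\bL_{n+1}$ has the same kernel and cokernel as $y-y^{-1}:\bL\to\bL$. This map anticommutes with $\theta$. Hence, $\tau(\bL_n)+\tau(\bL_{n+1})$ is the Lefschetz number of $\theta$ on the Koszul complex of $x-1$ and $y-y^{-1}$ on $\bL$. These two functions cut out the two fixed points $p,p'$ at which $x=1$. So $\tau(\bL_n)=t_p+t_{p'}$.

By \eqref{e.special}, $\bL$ has finite rank over $\C[x^{\pm1}]$. So its support has dimension at most one, and its rank is $\frac12\sum n_C\|\alpha\|_C$. Repeating the argument with $-x$ in place of $x$ and adding the results, we get
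\begin{equation}\label{e.four}
4\dim\cS(M(\alpha))\geq\sum_Cn_C\|\alpha\|_C-\sum_pt_p.
\end{equation}

\emph{Step 4: the choice of the lattice.} Let $\Lambda^\vee=\Ext^1_\cQ(\Lambda,\cQ)$. Since $\Hom(\bL,\cO)=0$, the long exact sequence of $0\to\cQ\xrightarrow{h}\cQ\to\cO\to0$ shows that $\Hom(\Lambda,\cQ)=0$, that $\Lambda^\vee$ has no $h$-torsion, and that $\Lambda^\vee/h$ embeds into $\Ext^1_\cO(\bL,\cO)$. The last module is $\Hom(\bL,\cO/f)$, for any $f\neq0$ annihilating $\bL$, so it has no non-zero submodules of finite length. The algebra $\cQ_K$ is hereditary, \cite{MP}, and so $\Lambda^{\vee\vee}\otimes K=\cF$. Replacing $\Lambda$ by $\Lambda^{\vee\vee}$, we can assume that $\bL$ has no non-zero submodules of finite length.

Then the minimal resolution of $\bL$ at $p$ has the form $0\to\cO_p^a\to\cO_p^a$. Its determinant defines the cycle $\sum n_CC$ near $p$ and vanishes to order at least $a$. Thus $|t_p|\leq a\leq\sum n_Cm_p(C)$, and \eqref{e.four} gives the statement.
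\end{proof}

\subsection{Norm curves in the support}
The module $\cS_R(M)$ may have $h$-torsion. We have to show that norm curves are not lost in passing from $R$ to $K$.

\begin{lemma}\label{l.torsion}
If $\chi$ is an irreducible character of a closed $3$-manifold $Z$ and $H^1(Z;\Ad\chi)=0$, then $ev_\chi$ vanishes on the $h$-torsion of $\cS_R(Z)$.
\end{lemma}

\begin{proof}
Take a Heegaard splitting $Z=H_1\cup_\Sigma H_2$. Links and handle slides in a handlebody can be pushed into a collar of its boundary, so
$$\cS_R(Z)=\cS_R(H_1)\otimes_{\cS_R(\Sigma)}\cS_R(H_2).$$
The three modules on the right are $R$-free. Reduce them modulo $h^n$. Commutators in $\cS_R(\Sigma)/h^n$ are divisible by $h$, so the elements not killed by $ev_\chi$ form an Ore set. Localize at it. The resulting ring and modules are free over $R/h^n$.

Modulo $h$, they are the local rings at $\chi$ of the character scheme of $\Sigma$ and of its subschemes given by $H_1$ and $H_2$. All three are smooth at $\chi$, and the subschemes have half dimension. They are transverse, since $H^1(Z;\Ad\chi)=0$. Hence, the derived tensor product of the localized modules is a complex of free $R/h^n$-modules whose reduction modulo $h$ has homology $\C$, in degree zero. Its zeroth homology is therefore $R/h^n$.

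So $ev_\chi$ lifts to an $R$-linear map $\cS_R(Z)\to R/h^n$, for every $n$. An element killed by $h^{n-1}$ is mapped into $hR/h^n$, so its evaluation is zero.
\end{proof}

\begin{proposition}\label{p.mult}
For every $C$, we have $n_C\geq\sum_D\deg(D\to C)$, where the sum is over the norm curves mapping to $C$.
\end{proposition}

\begin{proof}
Let $D$ be a norm curve and let $r$ be a slope. The number of zeros of $d\log u_r$ on $D$, with multiplicities, is bounded independently of $r$. So the number of simple zeros of $u_r-1$ tends to infinity with $\|r\|_D$. Discard the finitely many points $(\chi,u)$ at which $D$ is singular, $u$ is fixed by $\theta$, $\chi$ is reducible, or $\dim H^1(M;\Ad\chi)\neq1$. At each remaining simple zero, $\chi$ is a character of $M(r)$. The tangent vector of $D$ spans $H^1(M;\Ad\chi)$ and restricts non-trivially to $r$. So $H^1(M(r);\Ad\chi)=0$. By Lemma~\ref{l.torsion}, the $h$-torsion of $\cS_R(M)$ evaluates to zero at infinitely many points of $D$, and hence on all of $D$.

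Evaluation extends to a $\cQ$-linear map from $\cF_R$ to the function field $\C(D)$. This map kills $h$-torsion as well. Indeed, if $f\in\cF_R$ is torsion, then so is $tf+\theta(tf)\in\cS_R(M)$ for every $t\in\cQ$, and $t$ can have arbitrary values at a generic $u$ and at $\theta(u)$.

Thus the image of $\cF_R$ in $\cF$ maps to $\bigoplus_D\C(D)$. Traces and eigenvalues are coordinates on the variety of pairs, so the image of this map spans $\bigoplus_D\C(D)$ over $\C(C)$. The same is true for a large enough lattice contained in the image of $\cF_R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.skein}]
Let $\Delta=\Delta(\alpha,\beta)$. By Proposition~\ref{p.index},
$$4\big(\dim\cS(M(\alpha))+\dim\cS(M(\beta))\big)\geq\sum_Cn_C\big(\|\alpha\|_C+\|\beta\|_C-2m(C)\big).$$
If $u_r$ is non-constant on $C$, then $\|r\|_C\geq m(C)$, because $u_r^2-1$ vanishes at the fixed points. If $u_\alpha$ or $u_\beta$ is constant on $C$, then $C$ is a coset of a subtorus, with $m(C)\leq2$ and $\|\alpha\|_C+\|\beta\|_C=2\Delta$. So all terms are non-negative.

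Now let $C$ be the image of a norm curve. We use lattice points as in \cite{CGLS}. There are integers $i,j$, prime to $\Delta$, with $|i|,|j|\leq(\Delta-1)/2$, such that $(\alpha+j\beta)/\Delta$ and $(i\alpha+\beta)/\Delta$ are integral classes. Both have norm at least $m(C)$. Hence,
$$2m(C)\leq\frac{\Delta+1}{2\Delta}\big(\|\alpha\|_C+\|\beta\|_C\big)\leq\frac23\big(\|\alpha\|_C+\|\beta\|_C\big).$$
The statement follows from Proposition~\ref{p.mult}.
\end{proof}

\section{Short geodesics and volumes of characters}\label{s.volume}

Fix $\Z/2$-spheres $Y,Y'$. Let $\cH$ be the set of hyperbolic knot manifolds $M$ having slopes $\alpha,\beta$ at distance at least three, with $M(\alpha)\cong Y$ and $M(\beta)\cong Y'$. In this section ``bounded'' means bounded in terms of $Y$ and $Y'$ only. By Theorem~\ref{t.skein}, $\sum_D(\|\alpha\|_D+\|\beta\|_D)$ is bounded for $M\in\cH$.

\begin{proposition}\label{p.systole}
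The lengths of closed geodesics in the manifolds of $\cH$ have a positive lower bound.
\end{proposition}

\begin{proof}
Fix $J$ and suppose that $M\in\cH$ has a sufficiently short geodesic $\gamma$. Then $M-\gamma$ is hyperbolic and the normalized length of the meridian $\mu$ of $\gamma$ is as large as we wish, \cite{FPS}. Fix a very large $n$ and apply (F6) with the coefficients $(\mu/j,\,n\alpha)$, for $j=1,\dots,J$. We get cone structures on $Y$, with the angle $2\pi j$ along $\gamma$ and the angle $2\pi/n$ along the core of the filling.

Their holonomies factor through $\pi_1(M)$, and they lift to $SL_2(\C)$ since $H^2(M;\Z/2)=0$. Let $\chi_j$ be the resulting characters. Their volumes are those of the cone structures, which are positive and pairwise distinct by (F6). So the $\chi_j$ are irreducible and distinct.

By infinitesimal rigidity, $\dim H^1(M;\Ad\chi_j)\leq1$. Varying the second coefficient gives a curve through $\chi_j$ on which $u$ is non-constant. Suppose that $u_r$ is constant on it, for some $r\neq0$. By \eqref{e.unit}, $r$ has imaginary complex length. So does the second coefficient, which we can take independent of $r$. This is impossible, since complex length is a real isomorphism $H_1(\p M;\R)\to\C$ for these structures. So each $\chi_j$ lies on a norm curve.

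Thus $u_\alpha^2=e^{2\pi i/n}$ at $J$ distinct points of norm curves, and $J\leq\sum_D\|\alpha\|_D$. This is false for large $J$.
\end{proof}

The next statement rests on the rigidity of plane curves on which $\eta$ is exact. Related finiteness results for such curves are due to Guilloux and March\'e, \cite{GM}.

\begin{proposition}\label{p.osc}
The manifolds of $\cH$ have finitely many cusp shapes. There is a constant $c_0$ such that $\Vol\geq\vol(M)-c_0$ on the canonical curve of every $M\in\cH$.
\end{proposition}

\begin{proof}
Let $P(u,v)$ be the primitive integral polynomial defining the images in $\TT$ of the canonical curve and of its conjugates. It divides the $A$-polynomial, so its corner coefficients are $\pm1$, \cite{CL}. Its Newton polygon is two-dimensional and has bounded width with respect to two independent integral functionals. So its area is bounded and, after a change of basis, there are finitely many such polygons. We will show that the coefficients of $P$ are bounded. Then there are finitely many $P$. This suffices: the cusp shape is the slope of a branch of $\{P=0\}$ at a fixed point of $\theta$, and the bounded function $\Vol$ is determined by $\eta$ up to a constant.

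Suppose that $P_n=\sum c^n_{ij}u^iv^j$ have the same polygon and that $t_n=\max_{i,j}\log|c^n_{ij}|$ tends to infinity. Passing to a subsequence, let $a_{ij}=\lim t_n^{-1}\log|c^n_{ij}|\in[-\infty,1]$. Consider the piecewise affine function
$$\Phi(w_1,w_2)=\max_{i,j}(a_{ij}+iw_1+jw_2).$$
It equals $1$ at the origin, while its affine pieces given by the corners have constant term $0$. So two adjacent pieces have different constant terms, and their common edge lies on a line missing the origin. After a change of basis, that line is $w_2=b$, with $b\neq0$.

Let $I\times\{b\}$ be a segment in the interior of that edge and let $\ve>0$ be small. By Rouch\'e's theorem, there is $k>0$ with the following property. For large $n$ and $t_n^{-1}\log|u|\in I$, exactly $k$ roots $v$ of $P_n(u,\cdot)$ satisfy $|t_n^{-1}\log|v|-b|<\ve$. Their product $f(u)$ is a holomorphic function without zeros on an annulus, and $|t_n^{-1}\log|f|-kb|<k\ve$. If $2k\ve$ is less than the length of $I$, then $f$ has winding number zero. The $k$ roots over a generic circle $|u|=\mathrm{const}$ form a cycle in $\{P_n=0\}$, on which the period of $\eta$ is
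$$\pm\oint\log|f|\,d\arg u.$$
This is non-zero for $\ve<|b|$, contradicting exactness.
\end{proof}

We now show that the degenerations of the canonical curve take place in a small part of $M$. We use natural maps \cite{BCG}, following their application to ideal points by Francaviglia and Savini, \cite{FS}.

\begin{proposition}\label{p.bad}
Every $M\in\cH$ contains a closed set $B$, whose $1/500$-neighborhood has bounded volume, such that no loop in $M-B$ represents a parabolic element of $\pi_1(M)$.
\end{proposition}

\begin{proof}
Consider first a closed hyperbolic $3$-orbifold $O$ and a representation $\rho$ of its group in $PSL_2(\C)$ with $\Vol(\rho)\geq\vol(O)-c_0$. Choose a continuous $\rho$-equivariant map $f:\HH^3\to\HH^3$ and $t\in(2,3)$. For $p\in\HH^3$, let $\mu_p$ be the probability measure on $\p\HH^3$ proportional to $\int e^{-t\,d(p,q)}\nu_{f(q)}\,dq$, where $\nu$ denotes visual measure. The natural map $\Psi$ sends $p$ to the barycenter of $\mu_p$. It is $C^1$ and equivariant, and $\int_O\Jac\Psi=\Vol(\rho)$.

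Let $H_p=\int dB_\xi\otimes dB_\xi\,d\mu_p(\xi)$, where $B_\xi$ are the Busemann functions, differentiated at $\Psi(p)$. This is a positive form of trace one. Let $e(p)$ be its largest eigenvalue. The estimates of \cite{BCG} are
$$\|d\Psi\|\leq\frac{t}{1-e},\qquad|\Jac\Psi|\leq\Big(\frac{t^2}3\Big)^{3/2}\frac{(\det H)^{1/2}}{\det(1-H)}\leq\Big(\frac t2\Big)^3.$$
We have $\det H\leq e(1-e)^2/4$ and $\det(1-H)\geq e(1-e)$. So $|\Jac\Psi|\leq\frac89(t/2)^3$ wherever $e\geq3/4$. For $t$ close to $2$, the set $\{e\geq3/4\}\subset O$ therefore has volume at most $9c_0+1$.

Where $e\leq9/10$, we have $\|d\Psi\|\leq30$, and differentiation of $H_p$ shows that $e$ has Lipschitz constant at most $2t+2\|d\Psi\|\leq66$. So the $1/500$-neighborhood of $B_\rho=\{e\geq9/10\}$ lies in $\{e\geq3/4\}$. Moreover, a loop of length $\ell$ in $O-B_\rho$ has translation length at most $30\ell$ under $\rho$.

Now let $x$ be an ideal point of the canonical curve of $M$ at which some $u_r$ has a pole, and let $s$ be the slope with $\mathrm{ord}_x\,u_s=0$. By \eqref{e.unit}, there are characters $\chi_j\to x$ at which $u_s$ is a root of unity, of order tending to infinity. They come from representations $\rho_j$ of orbifold fillings $O_j$ of $M$ along $s$. For large $j$ these orbifolds are hyperbolic, they have smaller volume than $M$, and they converge to $M$ geometrically. By Proposition~\ref{p.osc}, the above applies to $\rho_j$.

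Let $B_x\subset M$ be the Hausdorff limit of a subsequence of the sets $B_{\rho_j}$. Its open $1/500$-neighborhood has volume at most $9c_0+1$. The trace of any loop in $M-B_x$ is bounded along that subsequence, so it has no pole at $x$.

Since the canonical curve is a norm curve, it has two such ideal points $x,x'$ with different slopes. The trace of each non-trivial peripheral element has a pole at one of them. Take $B=B_x\cup B_{x'}$.
\end{proof}

\section{Finiteness for hyperbolic knots}\label{s.hyp}

\begin{theorem}\label{t.hyp}
The set $\cH$ is finite.
\end{theorem}

\begin{proof}
Suppose that $M_1,M_2,\ldots\in\cH$ are distinct. Only finitely many hyperbolic manifolds have bounded volume and no short geodesics, so $\vol(M_n)\to\infty$ by Proposition~\ref{p.systole}. Fix $\ve$ so small that the $\ve$-thin part of every $M_n$ is its cusp. The boundary torus $T$ of that cusp has bounded diameter, by Proposition~\ref{p.osc}. With base points on $T$, a subsequence converges geometrically to a hyperbolic manifold $M_\infty$. Its thin part is a single cusp of rank two, and its thick part $M^0_\infty$ is not compact. Compact subsets of $M_\infty$ embed into $M_n$ for large $n$, and hence into $Y$. We will pass to further subsequences without comment.

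\emph{Step 1: a surface around the cusp.} In the thick part of $M_n$, the set $B$ of Proposition~\ref{p.bad} is covered by a bounded number of unit balls. Each of them either stays at a bounded distance from $T$ or goes to infinity. So there is a compact set in $M^0_\infty$ outside of which no loop is parabolic. Take a closed surface outside of that set which separates $T$ from infinity, and compress it as much as possible. It still separates $T$ from infinity, and it still carries no parabolic loops.

Let $W\subset M^0_\infty$ be the complementary component containing $T$, together with all compact regions bounded by its other boundary components. Then $W$ is compact and $\p W=T\cup F_1\cup\dots\cup F_k$, with $k\geq1$. Each $F_i$ is incompressible in $M_\infty$, has genus at least two, carries no parabolics, and bounds a non-compact region $U_i$ outside of $W$. Consequently, $W$ is irreducible and atoroidal, and no essential annulus of $W$ meets $T$. Let $U_i^n$ be the side of $F_i$ in $M_n$ which misses the cusp. Then $\vol(U_i^n)\to\infty$.

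\emph{Step 2: no $F_i$ is quasi-Fuchsian in $M_\infty$.} Suppose that $F_i$ is. By the stability of quasi-Fuchsian groups, for large $n$ the surface $F_i$ is incompressible in $M_n$ and carries no parabolics. Moreover, the convex hull of each of its lifts to $\HH^3$ lies within a distance $d$ of that lift, with $d$ independent of $n$. By (F1), $F_i$ is incompressible in $Y$ or in $Y'$. So $U_i^n$ embeds, with incompressible boundary, into a prime summand $Z$ of one of them.

Make $F_i$ normal in a fixed triangulation of $Z$. It cuts each tetrahedron into at most six exceptional pieces and some prisms between parallel disks. The prisms in $U_i^n$ form an $I$-bundle. Its horizontal boundary lies in $F_i$ and its vertical boundary consists of boundedly many rectangles. So its base has bounded topology, and $U_i^n$ has a triangulation with a number of tetrahedra bounded independently of $n$.

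Straighten that triangulation in $M_n$. The boundary stays within the distance $d$ of $F_i$ during this homotopy. So the straight tetrahedra cover all points of $U_i^n$ which are farther from $F_i$. This bounds $\vol(U_i^n)$, a contradiction.

By \cite{Bo}, the cover of $M_\infty$ corresponding to $\pi_1(F_i)$ therefore has a degenerate end. By the covering theorem \cite{Ca}, that end finitely covers a product end of $M_\infty$. Since $F_i$ is embedded and two-sided, it is parallel to a cross-section of that product. Thus each $U_i\cong F_i\times[0,\infty)$ is a degenerate end. Let $\lambda_i$ be its ending lamination.

\emph{Step 3: the choice of a filling.} On $T$ we can assume that the slopes $\alpha,\beta$ do not depend on $n$. Indeed, otherwise one of them is long, and (F6) bounds $\vol(M_n)$ in terms of $Y$ or $Y'$. We claim that one of $W(\alpha)$, $W(\beta)$ has incompressible boundary and has no connected summand of the form $F_i\times I$.

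Suppose not. By (F1), one of them, say $W(\beta)$, has incompressible boundary, so it has a product summand. If it is reducible, then $W(\alpha)$ is irreducible with incompressible boundary, by (F2) and (F3). So $W(\alpha)$ is a product. After renaming the slopes, we can therefore assume that $W(\beta)=F_1\times I$. By (F5), $W(\alpha)$ must then be reducible. By (F4), $W$ contains an essential annulus.

Cut $W$ along that annulus and let $W_1$ be the piece containing $T$. In $F_1\times I$ the annulus is either vertical or it cuts off a solid torus containing $T$. So $W_1(\beta)$ is a handlebody, while $W_1(\alpha)$ is reducible. Compress $\p W_1-T$ in $W_1$ as much as possible and keep the piece $W_2$ containing $T$. Then $W_2$ is irreducible with incompressible boundary, $W_2(\beta)$ is a handlebody of positive genus, and $W_2(\alpha)$ is reducible. This contradicts (F2) and proves the claim.

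\emph{Step 4: gluing.} Assume that $W(\beta)$ is as in the claim. Decompose it into prime summands, and cut them along their JSJ tori. Let $W'$ be a piece whose boundary contains some of the $F_i$. It is irreducible and atoroidal, with incompressible boundary. It is not an $I$-bundle: products were excluded in Step 3, and $Y'$ contains no non-orientable closed surfaces. By \cite{Oh,NS2}, the interior of $W'$ has a complete hyperbolic metric in which the tori are cusps and each $F_i\subset\p W'$ faces a degenerate end with the lamination $\lambda_i$.

We glue metrics as in \cite{NS1}. By \cite{BCM}, that end is bi-Lipschitz to $U_i$, by a map respecting $F_i$. As base points exit the two ends, this map converges to a bi-Lipschitz map between doubly degenerate manifolds. By Sullivan's rigidity, the limit map is homotopic to an isometry. So the two ends contain compact product regions which are as close to being isometric as we wish, in the $C^2$ sense and compatibly with the markings. For large $n$, the region in $U_i$ also embeds almost isometrically into $U_i^n$.

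Use the metric of $W'$ on the inner side of these regions and the metric of $M_n$ on the outer side, and interpolate between them. We obtain a complete metric of finite volume, with curvature in $[-2,-1/2]$, on the interior of
$$V_n=W'\cup\bigcup_{F_i\subset\p W'}U_i^n.$$
Its volume tends to infinity. Hence, so does the simplicial volume of $V_n$, \cite{Gr}. The boundary tori of $V_n$ are incompressible.

Do this for all pieces $W'$. Then $Y'=M_n(\beta)$ is assembled from the manifolds $V_n$ and the other pieces by gluings along incompressible tori and by connected sums. Simplicial volume is additive under these operations, \cite{Gr}. So the simplicial volume of $Y'$ is at least that of $V_n$, for all large $n$. This is a contradiction.
\end{proof}

\section{Arbitrary knots and tangles}\label{s.general}

We say that a knot manifold is \underline{proper} if it is irreducible and is not a solid torus. Given proper knot manifolds $E_1,\dots,E_m$, a \underline{marked manifold} is a compact connected $3$-manifold $P$ whose boundary is identified with that of $E=\bigsqcup E_i$. We consider these up to homeomorphisms respecting the markings up to isotopy.

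\begin{lemma}\label{l.marked}
Let $Z$ be a $\Z/2$-sphere.\\
(1) Only finitely many $E$ as above embed into $Z$ with $\p E$ incompressible in $Z$.\\
(2) For each $E$, only finitely many marked $P$ satisfy $P\cup E\cong Z$. In particular, a proper knot manifold has finitely many slopes whose filling is $Z$.
\end{lemma}

\begin{proof}
If $\p E$ is incompressible in $Z$, then $Z$ has a prime decomposition along spheres missing $E$. In a prime summand, an incompressible torus is either a JSJ torus or it is vertical in a Seifert piece with planar base. Hence, there are finitely many systems of disjoint such tori, with at most two in each parallel class, up to homeomorphism. This proves (1).

By \cite{Jo}, twists along annuli and tori generate a finite index subgroup of the mapping class group of $E_i$. They act trivially on $H_1(\p E_i)$. So that group acts on $H_1(\p E_i)$ through a finite quotient, which proves (2) for $P$ with incompressible boundary.

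Any other $P$ is a connected sum of solid tori and of a manifold with incompressible boundary. By uniqueness of the prime decomposition, it remains to prove the last sentence of (2), for a proper knot manifold $E_1$. We use induction on the number of its JSJ pieces. Let $W$ be the piece containing $\p E_1$.

If $W$ is hyperbolic, then for all but finitely many slopes $s$ the manifold $W(s)$ is a hyperbolic piece of $E_1(s)$ with a geodesic too short to occur in $Z$. So let $W$ be Seifert, with fiber $\varphi\neq s$. There are three possibilities.
\begin{itemize}
\item $W(s)$ is closed. Then $\Delta(s,\varphi)$ is bounded in terms of $Z$, and $|H_1(Z)|$ determines the distance from $s$ to the rational longitude, which is not $\varphi$.
\item $W(s)$ has non-empty incompressible boundary. Then it has finitely many marked types, by the above. The kernel of $H_1(\p W(s);\Q)\to H_1(W(s);\Q)$ determines $s$.
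\item $W(s)$ is a solid torus. Then its meridian determines $s$, and we apply the inductive assumption to the closure of $E_1-W$.
\end{itemize}
Each possibility leaves finitely many $s$.
\end{proof}

\begin{theorem}\label{t.triples}
For any $\Z/2$-spheres $Y,Y'$ there are finitely many triples $(M,\alpha,\beta)$ such that $M$ is a proper knot manifold, $M(\alpha)\cong Y$, $M(\beta)\cong Y'$, and $\Delta(\alpha,\beta)\geq3$.
\end{theorem}

\begin{proof}
By Lemma~\ref{l.marked}, it is enough to show that there are finitely many $M$. Let $W$ be the JSJ piece containing $\p M$, and let $E_1,\dots,E_m$ be the components of its complement. They are proper knot manifolds, since all tori separate. Let $\Delta=\Delta(\alpha,\beta)$.

\emph{Case 1: $W$ is hyperbolic.} For $m=0$ this is Theorem~\ref{t.hyp}. Let $m>0$. By (F1), $\p E$ is incompressible in $Y$ or in $Y'$. By Lemma~\ref{l.marked}, we can assume that $E$ and the marked manifolds $W(\alpha)$, $W(\beta)$ are fixed.

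On each $\p E_i$ fix three slopes which vanish in $H_1(E_i;\Z/2)$ and have mutual distances greater than $64m$. The distance of two slopes is at most the product of their normalized lengths. So, for any $W$, two of the three have normalized length at least $8\sqrt m$.

Fill every $\p E_i\subset\p W$ along one such slope. By (F6), we get a hyperbolic knot manifold $M'$, in which the cores are geodesics of bounded length. The fillings $M'(\alpha)$ and $M'(\beta)$ are $\Z/2$-spheres from a finite list. By Theorem~\ref{t.hyp}, there are finitely many $M'$. Hence, there are finitely many manifolds $W$ together with the slopes used. The mapping class group of $W$ is finite, and this applies to two different slopes on each $\p E_i$. So there are finitely many gluings of $W$ to $E$.

In the remaining cases $W$ is Seifert, with fiber $\varphi$. Its base is planar and has $k$ cone points, where $m+k\geq2$.

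\emph{Case 2: $m+k\geq3$, or $\Delta(\alpha,\varphi)$ and $\Delta(\beta,\varphi)$ are not both equal to one.} After renaming the slopes, $\beta\neq\varphi$ and the base of $W(\beta)$ has at least three cone points and boundary circles in total. So $\p E$ is incompressible in $Y'$. By Lemma~\ref{l.marked}, there are finitely many $E$ and finitely many marked manifolds $W(\beta)$. Each of the latter has finitely many fibrations of this kind, and $W$ is the exterior of a fiber in one of them.

\emph{Case 3: $m+k=2$ and $\Delta(\alpha,\varphi)=\Delta(\beta,\varphi)=1$.} With suitable signs, $\beta=\alpha+\Delta\varphi$.

If $m=0$, let $p,q$ be the orders of the cone points. The function $|H_1(M(r))|$ is the absolute value of a linear form in $r$, and it equals $pq$ at $\varphi$. So $\Delta pq\leq|H_1(Y)|+|H_1(Y')|$, which leaves finitely many $M$.

If $m=2$, then $W(\alpha)$ and $W(\beta)$ are copies of $T^2\times I$. There are finitely many possibilities for $E$ and for the two markings. The markings differ by the $\Delta$-th power of a twist along $\varphi$. So they determine $\varphi$, and hence $M$.

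If $m=1$, let $p$ be the order of the cone point. Then $W(\alpha)$ and $W(\beta)$ are solid tori, with meridians $\alpha'$ and $\beta'=\alpha'\pm p\Delta\varphi$, where $\Delta(\alpha',\varphi)=p$. Thus $(E_1,\alpha',\beta')$ is a triple as in the statement, of distance $p^2\Delta$. Neither $\alpha'-\beta'$ nor $\alpha'+\beta'$ is divisible by $p^2\Delta$, so this triple belongs to Case 1 or Case 2. Hence, there are finitely many such triples. Each of them bounds $p$ and leaves finitely many choices of $\varphi$, and these data determine $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Write the exterior of the knot as $M\#Z$, with $M$ irreducible and $Z$ closed. There are finitely many possibilities for $Z$, $M(\alpha)$ and $M(\beta)$, since they are summands of $Y$ and $Y'$. If $M$ is proper, apply Theorem~\ref{t.triples}. If $M$ is a solid torus, then $|H_1(M(\alpha))|$ leaves finitely many $\alpha$, up to homeomorphisms of $M$.
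\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.tangle}]
A solution $X$ has no closed components. Its local knots are summands of both $L_1$ and $L_2$, so there are finitely many possibilities for them. Removing them replaces \eqref{e.sys} by one of finitely many systems. So we can assume that $X$ has no local knots.

The double branched cover $M$ of $X$ is then irreducible, \cite{Li}. The tangles $T_1,T_2$ lift to slopes $\alpha,\beta$ whose distance is that of the system. The corresponding fillings are the double branched covers of $L_1$ and $L_2$, which are $\Z/2$-spheres. If $M$ is a solid torus, then $X$ is rational, and there are at most two such solutions, \cite{ES}. Otherwise there are finitely many triples $(M,\alpha,\beta)$, by Theorem~\ref{t.triples}.

By the equivariant torus theorem and the orbifold theorem \cite{BP}, the covering involution can be conjugated to preserve the JSJ decomposition of $M$ and to act geometrically on its pieces. So it lies in one of finitely many conjugacy classes, cf.~\cite{Zi}. The involution determines $X$ up to a homeomorphism of the ball. The slopes $\alpha,\beta$ then fix the parametrization of its boundary up to finite ambiguity, because only finitely many mapping classes of the $4$-punctured sphere preserve two distinct slopes.
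\end{proof}

\end{document}
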